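\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathsf E}
\newcommand{\e}{\mathsf e}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\lap}{\lessapprox}
\newcommand{\wD}{\widetilde\Delta}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Stochastic MHD at the second LPS endpoint]{Non-uniqueness of probabilistically strong solutions to 3D stochastic magnetohydrodynamic equations near the second LPS endpoint}
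\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 3D magnetohydrodynamic (MHD) equations on the torus with additive noise and dissipation $(-\Delta)^\alpha$, $1\le\alpha<5/4$. From every divergence-free datum in $L^2_x$ we construct infinitely many global probabilistically strong solutions that are continuous in $H^s_x\cap L^p_x$ for positive times, and up to time zero if the datum is regular. If $7/6\le\alpha<5/4$, or if the magnetic datum and the magnetic noise vanish, this holds for all $s<5/2-2\alpha$ and $p<3/(2\alpha-1)$. This range is sharp at the time-uniform endpoint of the Lady\v{z}henskaya--Prodi--Serrin (LPS) criteria. In particular, for every smooth datum, uniqueness for the 3D Navier--Stokes equations fails in $C_tL^p_x$ for each $p<3$. For the coupled system with $\alpha=1$ we reach $p<(3+\sqrt3)/2$. The proof uses one travelling vortex per dyadic scale. The vortices are placed by a balancing rule, and the resulting sampling error is absorbed by the dissipation.
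\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Classical stochastic MHD}
This paper deals with the incompressible MHD system on $\T^3=[-\pi,\pi]^3$,
\begin{equation}\label{smhd}
\left\{\begin{aligned}
&du+\big(-\nu_1\Delta u+u\cdot\nabla u-B\cdot\nabla B+\nabla P\big)dt=dW^{(1)},\\
&dB+\big(-\nu_2\Delta B+u\cdot\nabla B-B\cdot\nabla u\big)dt=dW^{(2)},\\
&\dv u=\dv B=0,
\end{aligned}\right.
\end{equation}
where $\nu_1,\nu_2>0$. The noise $W=(W^{(1)},W^{(2)})$ is a Wiener process on a stochastic basis $(\Omega,\mathcal F,(\mathcal F_t),\mathbf P)$, with trace-class covariance in $H^4_\sigma\times H^4_\sigma$. The subscript $\sigma$ indicates divergence-free and mean-free fields. Either component of $W$ may vanish. When $B\equiv0$, \eqref{smhd} is the system of Navier--Stokes equations (NSE).

The scaling-critical LPS spaces $L^\gamma_tL^p_x$, $2/\gamma+3/p=1$, have two endpoints, $L^2_tL^\infty_x$ and $C_tL^3_x$. After the work of Buckmaster and Vicol \cite{BV}, Cheskidov and Luo \cite{CL1} showed that the first endpoint is sharp for uniqueness for NSE. Li, Zeng and Zhang \cite{LZZ} did the same for MHD. Global probabilistically strong solutions of the stochastic NSE were found by Hofmanov\'a, Zhu and Zhu \cite{HZZ}. For \eqref{smhd}, Cao, Li and Zhang \cite[Theorem 1.1]{CLZ} constructed infinitely many such solutions in $L^\gamma_tL^p_x$ from every $L^2$ datum, provided $\gamma<2$.

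Much less is known near the second endpoint. The solutions of \cite{BV} lie in $C_tH^s_x$ for a small $s>0$. The best explicit exponent that we know from convex integration is due to Nguyen and Wang \cite{NW}, who prove non-uniqueness for NSE in $C_tL^p_x$ with $p=2+5/35999$, for a dense set of data. For MHD, non-uniqueness in $C_tL^2_x$ is due to Miao and Ye \cite{MY}. Cheskidov, Zeng and Zhang \cite{CZZ} extended it to all $L^2$ data and observed that their method allows additive noise. The second endpoint has been reached when the critical exponent is at most $2$, namely for the 2D NSE \cite{CL2} and for the 3D NSE above the Lions exponent \cite{LQZZ}.

By different methods, Hou, Wang and Yang \cite{HWY} and Hou, Qin, Song and Zhang \cite{HQSZ} obtain non-unique Leray--Hopf solutions of NSE on $\R^3$ that lie in $L^\infty_tL^p_x$ for $2\le p<3$. They start from particular singular data outside $L^3$. Non-uniqueness in borderline spaces of Besov or $BMO^{-1}$ type is studied in \cite{CP,CDP,Dai,Fujii}.

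Our aim is to approach the second endpoint for \emph{every} datum and in the presence of noise.

\begin{theorem}\label{thm1}
Let $u_0,B_0\in L^2_\sigma$, $s\ge0$ and $p\ge2$. Assume one of the following.
\begin{enumerate}
\item[(i)] $s<\frac{3-\sqrt3}{6}=0.211\ldots$ and $p<\frac{3+\sqrt3}{2}=2.366\ldots$.
\item[(ii)] $B_0=0$, $W^{(2)}=0$, $s<\frac12$ and $p<3$.
\end{enumerate}
Then \eqref{smhd} has infinitely many global probabilistically strong and analytically weak solutions with datum $(u_0,B_0)$ and paths in $C((0,\infty);H^s_x\cap L^p_x)$. If $u_0,B_0\in H^3_x$, the paths can be taken in $C([0,\infty);H^s_x\cap L^p_x)$. In case (ii) the solutions have $B\equiv0$.
\end{theorem}

\begin{remark}
$(i)$ For the values of $p$ above, the restriction $\gamma<2$ of \cite[Theorem 1.1]{CLZ} is removed altogether, away from $t=0$ if the datum is rough.

$(ii)$ Case (ii) is sharp, since $C_tL^3_x\supset C_tH^{1/2}_x$ is a uniqueness class; see \cite{FLT} and \cite[Theorem 1.5]{CLZ}. To our knowledge it is new even for the deterministic NSE with $u_0=0$.

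$(iii)$ A statement for every datum cannot hold in all supercritical spaces. For example, solutions of the deterministic NSE in $L^4_{t,x}$ satisfy the energy equality \cite{Galdi}, so they vanish if $u_0=0$.
\end{remark}

\subsection{Hyper-dissipative stochastic MHD: below the Lions exponent}
More generally, for $1\le\alpha<5/4$ we consider
\begin{equation}\label{hmhd}
\left\{\begin{aligned}
&du+\big(\nu_1(-\Delta)^\alpha u+u\cdot\nabla u-B\cdot\nabla B+\nabla P\big)dt=dW^{(1)},\\
&dB+\big(\nu_2(-\Delta)^\alpha B+u\cdot\nabla B-B\cdot\nabla u\big)dt=dW^{(2)},\\
&\dv u=\dv B=0,\qquad (u,B)(0)=(u_0,B_0).
\end{aligned}\right.
\end{equation}

\begin{definition}\label{def}
A probabilistically strong and analytically weak solution of \eqref{hmhd} is an $(\mathcal F_t)$-adapted process $(u,B)$ with values in $L^2_\sigma\times L^2_\sigma$, defined on the given basis, with the following properties almost surely. Its paths lie in $L^2_{\rm loc}([0,\infty);L^2_x)$. For every $t\ge0$, the equations integrated over $[0,t]$ hold against all smooth divergence-free test fields.
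\end{definition}

In \cite[Theorem 1.4]{CLZ}, non-uniqueness is proved in $L^\gamma_tW^{s,p}_x$ for
\[
0\le s<\frac{2\alpha}{\gamma}+\frac{2\alpha-2}{p}+1-2\alpha .
\]
This region contains no point with $\gamma=\infty$, and none with $\gamma\ge2$ and $p\geq2$. At $\gamma=\infty$ the critical spaces include $C_tH^{5/2-2\alpha}_x$ and $C_tL^{3/(2\alpha-1)}_x$. Solutions are unique in these two spaces when $\nu_1=\nu_2$ \cite[Theorem 1.5]{CLZ}.

For $\alpha\ge7/6$ put $\kappa_\alpha=3/4$ and $\eta_\alpha=0$. For $1\le\alpha\le7/6$ define $\kappa_\alpha\in[3/4,1)$ and $\eta_\alpha\in[0,5-4\alpha)$ by
\begin{equation}\label{kappa}
(3-2\alpha)\kappa_\alpha^2+3(\alpha-1)\kappa_\alpha=\frac34,\qquad
\eta_\alpha=3-2\alpha-\frac1{2\kappa_\alpha}.
\end{equation}
Set
\[
s_\alpha=\frac{5-4\alpha-\eta_\alpha}{2(1+\eta_\alpha\kappa_\alpha)},\qquad
p_\alpha=2+\frac{5-4\alpha-\eta_\alpha}{2\alpha-1+\eta_\alpha(\kappa_\alpha+\frac12)}.
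\]
Then $s_1=\frac{3-\sqrt3}6$ and $p_1=\frac{3+\sqrt3}2$. For $7/6\le\alpha<5/4$, these are the critical exponents $s_\alpha=\frac52-2\alpha$ and $p_\alpha=\frac3{2\alpha-1}$.

\begin{theorem}\label{thm2}
Let $1\le\alpha<5/4$, $u_0,B_0\in L^2_\sigma$, $s\ge0$ and $p\ge2$. Assume one of the following.
\begin{enumerate}
\item[(M)] $s<s_\alpha$ and $p<p_\alpha$.
\item[(H)] $B_0=0$, $W^{(2)}=0$, $s<\frac52-2\alpha$ and $p<\frac3{2\alpha-1}$.
\end{enumerate}
Then \eqref{hmhd} has a family of probabilistically strong and analytically weak solutions such that, for all $0<T_1<T_2$ and all finite $r,\gamma\geq1$,
\begin{equation}\label{class}
u,B\in L^r_\Omega C([T_1,T_2];H^s_x\cap L^p_x)\cap L^r_\Omega L^\gamma(0,T_2;L^2_x).
\end{equation}
Their restrictions to any such interval $[T_1,T_2]$ have infinitely many different laws. If $u_0,B_0\in H^3_x$, the family can be chosen so that \eqref{class} holds with $T_1=0$. In case (H) the solutions have $B\equiv0$.
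\end{theorem}

Thus the second endpoint is sharp for the coupled system, with arbitrary data and noise, when $7/6\le\alpha<5/4$. It is sharp for NSE for all $1\le\alpha<5/4$. By Sobolev embedding, in these cases uniqueness fails in every supercritical space $C_tW^{s,p}_x$ with $s\ge0$ and $p\ge2$. For $\alpha\ge5/4$ there are no such spaces.

We have not reached the critical exponents for the coupled system when $1\le\alpha<7/6$. Our region of non-uniqueness is added to that of \cite{CLZ}, which we do not reprove.

\subsection{Comments on the intermittent flows}
Let $\alpha=1$. We measure the error as a force in $L^1_x$, and we allow it the mass $S\sim2^{\eta n}$ at frequency $2^n$. The endpoint corresponds to $\eta\to0$. Since the allowance grows with $n$, an error does not have to be made small. It is enough to move it to higher frequencies without increasing its mass much.

A travelling solution of the ideal equations does this if it is inflated, moved over a distance of about $2^{-n}$ and deflated again. In case (H) we use Hill's spherical vortex \cite{Hill}. In case (M) we use a Lamb--Chaplygin dipole \cite[\S165]{Lamb} that carries an axial velocity and an axial magnetic field. Travelling dipoles of variable size were introduced into convex integration by Bru\`e, Colombo and Kumar \cite{BCK}, and Hill's vortex by Nguyen and Wang \cite{NW}. Correcting errors one frequency band at a time, and placing new flows away from old ones, are ideas from the intermittent Euler schemes \cite{NV,GKN}.

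The new point is that only \emph{one} vortex per dyadic scale is present at any time. It does not cancel the stress. It is a single sample from a probability law whose mean cancels the stress. The sampling errors drive a linear transport--diffusion equation, and the samples are chosen one after another to keep its solution small. Correctors based on the heat equation appear in \cite{MY,CZZ}. The rule of choice is the method of conditional expectations from discrepancy theory, see \cite{AS}. It needs no extra randomness and no knowledge of the future, so the solutions are adapted.

The loss in case (M) has a geometric cause. Magnetic flux is carried by a tube and not by a ball. At equal energy a tube is slower, so it gives fewer samples per unit time. This is reflected in the two conditions \eqref{cond} below.

Section \ref{sec2} states the iterative estimates, and Section \ref{sec3} treats the noise. The perturbations are built in Section \ref{sec4}, and the new error is estimated in Section \ref{sec5}. The theorems are proved in Section \ref{sec6}. Three elementary lemmas are collected in the Appendix.

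\medskip
\paragraph{\bf Notations}
We write $\|\cdot\|_p$ for the norm of $L^p(\T^3)$, and $\|\cdot\|_1$ also for the mass of a measure. The Leray projection onto divergence-free and mean-free fields is $\PP$. Linear operators act on each member of a pair of fields, and $(\dv R)_i=\partial_jR_{ij}$.

Fix a radial $\chi_0\in C_c^\infty(B_2)$ that equals $1$ on $B_1$. Let $P_j$ be the Fourier multiplier with symbol $\chi_0(2^{-j}\xi)$, and put $\Delta_j=P_j-P_{j-1}$ and $\wD_j=P_{j+1}-P_{j-2}$. Then $P_{j-1}P_j=P_{j-1}$ and $\wD_j\Delta_j=\Delta_j$. On mean-free functions $\sum_{0\le j\le J}\Delta_j=P_J$. The operators $P_j$ and $\Delta_j\PP$ are uniformly bounded on $L^1$. Bernstein's inequalities are used without comment.

\section{Main iterative estimates}\label{sec2}

For divergence-free pairs $U=(u,B)$ and $U'=(u',B')$ let
\begin{gather*}
\A U=\big(\nu_1(-\Delta)^\alpha u,\ \nu_2(-\Delta)^\alpha B\big),\qquad
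Q(U,U')=\PP\big(u\cdot\nabla u'-B\cdot\nabla B',\ u\cdot\nabla B'-B\cdot\nabla u'\big),\\
U\odot U=\big(u\mathring\otimes u-B\mathring\otimes B,\ B\otimes u-u\otimes B\big),
\end{gather*}
where $\mathring\otimes$ is the trace-free tensor product. Then $Q(U,U')$ is $\PP\dv$ of a bilinear expression in $U$ and $U'$, and
\begin{equation}\label{skew}
Q(U,U)=\PP\dv(U\odot U),\qquad \langle Q(U,U'),U'\rangle=0 .
\end{equation}
The stress $U\odot U$ takes values in the space $\mathbb M$ of pairs consisting of a trace-free symmetric matrix and a skew-symmetric matrix. In case (H) all second components below are zero, and $\mathbb M$ denotes the first factor only.

Let $U_0=(u_0,B_0)$, $\zeta(t)=\int_0^te^{-(t-t')\A}dW(t')$ and $Z(t)=e^{-t\A}U_0+\zeta(t)$. Then $U=Z+Y$ solves \eqref{hmhd} if
\begin{equation}\label{Yeq}
\partial_tY+\A Y+Q(Z+Y,Z+Y)=0,\qquad Y(0)=0 .
\end{equation}

\medskip
\paragraph{\bf $\bullet$ Exponents.}
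Put $(\kappa,b,\eta_*)=(1,2,0)$ in case (H), and $(\kappa,b,\eta_*)=(\kappa_\alpha,\kappa_\alpha+\frac12,\eta_\alpha)$ in case (M). Choose $\eta\in(\eta_*,5-4\alpha)$ so close to $\eta_*$ that $\sigma:=5-4\alpha-\eta\in(0,1)$ satisfies
\begin{equation}\label{sp}
2s(1+\eta\kappa)<\sigma,\qquad (p-2)(2\alpha-1+\eta b)<\sigma .
\end{equation}
Let
\[
a=1-\frac b2\in\Big[0,\frac38\Big],\qquad
\vartheta=\frac{1+(5-4\alpha)\kappa}{2(1+\eta\kappa)}>\frac12 .
\]
The iteration closes because
\begin{equation}\label{cond}
a+\vartheta<1,\qquad 2\kappa-b<\kappa(2\alpha-2+\eta).
\end{equation}
In case (H) both inequalities are immediate. In case (M) they read
\[
1+(5-4\alpha)\kappa<(\kappa+\tfrac12)(1+\eta\kappa),\qquad (3-2\alpha-\eta)\kappa<\tfrac12 .
\]
At $\eta=\eta_\alpha$ these hold with equality if $\alpha\le7/6$, by \eqref{kappa}, and with $\le$ if $\alpha\ge7/6$. Hence they are strict for $\eta>\eta_\alpha$.

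Fix $\gamma_0\in(\sigma/2,1/2)$. We then choose $\ve>0$ small, and finally let $M_0$ be any sufficiently large number. Unless stated otherwise, constants in $\lesssim$ do not depend on $M_0$, on the level of the iteration, on time or on the sample path.

\medskip
\paragraph{\bf $\bullet$ Time slots.}
Let $I_0=[1,\infty)$ and $I_m=[2^{-m},2^{1-m})$ for $m\ge1$. Set
\[
K(t)=1+\|U_0\|_2+\|\zeta\|_{C^{\gamma_0}([0,t];H^3_x)},\qquad
M^*(t)=M_0\,K(t)^4\,(m+1)2^{\sigma m}\quad\text{for }t\in I_m .
\]
For the statement about $H^3$ data we use only one interval, $I_0=[0,\infty)$, and we replace $\|U_0\|_2$ by $\|U_0\|_{H^3}$.

Level $n$ is active on $I_m$ if $n\ge m$. In that case we divide $I_m$, from left to right, into \emph{slots of level $n$}. The slot that starts at $t_0$ has the parameters
\begin{equation}\label{par}
\la=2^n,\qquad M=M^*(t_0),\qquad S=M\la^\eta,\qquad \beta=M\la^{-\sigma}=S\la^{4\alpha-5}.
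\end{equation}
Its length $\tau$ is the largest power of $2$ that does not exceed $\la^{-2\alpha}S^{-b}$.

On $I_m$ the function $M^*$ is nondecreasing, and it is bounded on bounded sets by Lemma \ref{noise}. Hence the slots of level $n$ are dyadic intervals, they form a locally finite partition of $I_m$, and the slots of level $n+1$ refine them. Let $t_n=t_n(t)$ be the left end of the slot of level $n$ that contains $t$. An index, as in $M_{(i)}$, $S_i$ or $\beta_i$, marks the parameters of the slot of level $i$ at the same time. Parameters without index belong to level $n$. For $m\le i\le n$ we have
\begin{equation}\label{mono}
M_0\le M_{(i)}\le M,\qquad S_i\,2^{\eta(n-i)}\le S .
\end{equation}

We write $X\lap X'$ if $X\lesssim S^{C\ve}X'$ with an absolute constant $C$, and $X\approx X'$ if this holds in both directions. Since $S\ge2^{\eta n}$, we have $n+1\lesssim\log S\lap1$.

\medskip
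\paragraph{\bf $\bullet$ Norms and relaxed equations.}
At level $n$, fields and errors are measured by
\[
|f|_{k,q}=\la^{\frac3q-k-2\alpha+1}\|\nabla^kf\|_q,\qquad
[f]_n=\sum_{j\ge0}2^{-j+\sigma\max\{j,n\}}\|\Delta_jf\|_1 .
\]
The first is the norm of $f$ after the length $\la^{-1}$ has been rescaled to $1$ by the scaling of \eqref{hmhd}. Passing from level $i$ to level $n$ multiplies it by $2^{(n-i)(3/q-k-2\alpha+1)}$.

At level $n$ we add a vortex $w_n$ and a corrector $v_n$. Both are zero where level $n$ is inactive. Put $Y_n=\sum_{i\le n}(w_i+v_i)$ and $Y_{-1}=0$. Where level $n$ is active, put $Z_n(t)=e^{-t\A}U_0+\zeta(t_n)$ and
\begin{align*}
f_n'&=\partial_tY_{n-1}+\A Y_{n-1}+Q(Z_n+Y_{n-1},Z_n+Y_{n-1}),\\
f_n&=\partial_tY_n+\A Y_n+Q(Z_n+Y_n,Z_n+Y_n).
\end{align*}
Step $n$ removes the low frequencies $g_n:=P_nf_n'$. It creates the new error $e_n:=f_n-(1-P_n)f_n'$. Statements about errors hold for almost every $t$.

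\begin{proposition}[Main iterative estimates]\label{main}
There are divergence-free and mean-free pairs $w_n,v_n$, $n\ge0$, that are continuous in time in $H^1_x$ and locally Lipschitz in time in $L^1_x$, with the following properties. On each slot of level $n$ they are measurable with respect to $\mathcal F_{t_n}$, and
\begin{gather}
|w_n|_{0,2}\lesssim S^{\frac12},\qquad |w_n|_{1,2}\lap S^{\frac12+\kappa},\qquad |w_n|_{0,\infty}\lap S^b,\qquad |w_n|_{1,1}\lap S^{\frac12},\label{iw}\\
|v_n|_{0,2}+|v_n|_{3,2}\lap S^a,\label{iv}\\
\|w_i\otimes w_n\|_1\lap\beta S^{-\kappa}\quad(i<n),\label{iww}\\
[e_n]_n\le MS^{-\delta},\qquad \delta:=\eta\ve^2/2.\label{ie}
\end{gather}
Moreover, $w_n$ vanishes at the ends of each slot, and $\|w_n\|_2^2\gtrsim\beta$ at its midpoint.
\end{proposition}

By the Gagliardo--Nirenberg inequalities, \eqref{iv} also bounds $|v_n|_{1,2}$, $|v_n|_{2,2}$, $|v_n|_{0,\infty}$ and $|v_n|_{1,\infty}$. Since $a\le3/8$, we have for small $\ve$
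\begin{equation}\label{L2}
\|w_n\|_2\lesssim\beta^{1/2},\qquad \|v_n\|_2\lesssim\beta^{1/2}S^{-1/10}.
\end{equation}

We prove the proposition by induction on $n$ in Sections \ref{sec3}--\ref{sec5}. There the levels $i<n$ are assumed to have been built by the same procedure, and $t\in I_m$ with $m\le n$.

\section{Regularity of stochastic convolutions}\label{sec3}

\begin{lemma}\label{noise}
The process $K$ is adapted, and $K(t)$ has finite moments of all orders. Moreover,
\begin{gather}
\|Z_n\|_2+\la^{-1}\|\nabla Z_n\|_2+|Z_n|_{1,2}+|Z_n|_{0,\infty}+|Z_n|_{1,\infty}\lesssim K(t_n)\le M^{1/4},\label{Z1}\\
\|Z_n-Z_{n-1}\|_{C^1_x}\lesssim M^{1/4}\,4^{-\gamma_0n}\qquad(n>m).\label{Z2}
\end{gather}
\end{lemma}

\begin{proof}
For $\mu>0$ and $t'<t$ one has
\[
\int_{t'}^te^{-2\mu(t-r)}dr+\int_0^{t'}\big|e^{-\mu(t-r)}-e^{-\mu(t'-r)}\big|^2dr\le2(t-t').
\]
It\^o's isometry in each Fourier mode gives $\mathbf E\|\zeta(t)-\zeta(t')\|^2_{H^4}\lesssim t-t'$. Since $\zeta$ is Gaussian, Kolmogorov's criterion yields the first claim.

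For $L^2$ data we have $t\ge2^{-m}\ge\la^{-1}$. Hence $\|\nabla^ke^{-t\A}U_0\|_2\lesssim\la^{k/2}\|U_0\|_2$ and $\|\nabla^ke^{-t\A}U_0\|_\infty\lesssim\la^{k/2+3/4}\|U_0\|_2$. Together with $H^3\subset C^1$ this gives \eqref{Z1}. For $H^3$ data the embedding alone suffices. Finally, $0\le t_n-t_{n-1}\le4^{1-n}$, which gives \eqref{Z2}.
\end{proof}

\begin{lemma}\label{supply}
We have $[g_n]_n\lesssim M_0^{-\delta}M$.
\end{lemma}

\begin{proof}
Put $E_m=f'_m=Q(Z_m,Z_m)$, and $E_i=e_{i-1}+(f_i'-f_{i-1})$ for $m<i\le n$. Then $f'_i=E_i+(1-P_{i-1})f'_{i-1}$. Since $(1-P_i)(1-P_{i-1})=1-P_i$, it follows that
\begin{equation}\label{tele}
f_n'=E_n+(1-P_{n-1})\sum_{m\le i<n}E_i,\qquad g_n=P_nE_n+\Delta_n\sum_{m\le i<n}E_i .
\end{equation}
Hence $[g_n]_n\lesssim\sum_{i=m}^n[E_i]_i$. By Lemma \ref{type} with $h=1$,
\begin{equation}\label{crude}
[\PP\dv R]_i\lesssim(i+1)2^{\sigma i}\big(\|R\|_1+2^{-i}\|\nabla R\|_1\big).
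\end{equation}
With \eqref{Z1} this gives $[E_m]_m\lesssim(m+1)2^{\sigma m}K(t_m)^2\le M/M_0$.

For $i>m$ we have
\[
f_i'-f_{i-1}=Q(Z_i-Z_{i-1},Z_i+Y_{i-1})+Q(Z_{i-1}+Y_{i-1},Z_i-Z_{i-1}).
\]
By \eqref{iw} and \eqref{iv}, for small $\ve$,
\[
\|Y_{i-1}\|_1+2^{-i}\|\nabla Y_{i-1}\|_1\lesssim\sum_{m\le l<i}S_l^{C\ve}\beta_l^{1/2}\lesssim M^{2/3}.
\]
Therefore $[f_i'-f_{i-1}]_i\lesssim(i+1)2^{(\sigma-2\gamma_0)i}M^{11/12}$, by \eqref{crude} and Lemma \ref{noise}. Also $[e_{i-1}]_i\le2[e_{i-1}]_{i-1}\lesssim MM_0^{-\delta}2^{-\eta\delta i}$ by \eqref{ie}. Summing over $i$, we obtain
\begin{equation}\label{sumE}
\sum_{i=m}^n[E_i]_i\lesssim M_0^{-\delta}M. \qedhere
\end{equation}
\end{proof}

\section{Velocity and magnetic flows}\label{sec4}

Fix a slot $[t_0,t_0+\tau)$ of level $n$. Because the slots are nested, the restrictions of $Z_n$, $Y_{n-1}$ and $g_n$ to this slot are $\mathcal F_{t_0}$-measurable. A bar denotes the time average over the slot.

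\subsection{Intermittent flows}
The length $L$ of the path, the speed $c$ and a frequency cut-off $2^J$ are given by
\[
L=\la^{-1}S^{-\ve^2},\qquad c=L/\tau,\qquad J=n+\lceil\ve\log_2S\rceil .
\]
The thickness $\ell$ is defined by $c^2\ell^3=\beta$ in case (H), and by $c^2\ell^2L=\beta$ in case (M). Thus
\begin{equation}\label{sizes}
c\approx\la^{2\alpha-1}S^b,\qquad \ell\approx\la^{-1}S^{-\kappa},\qquad c\ell\approx\la^{2\alpha-2}S^{b-\kappa}.
\end{equation}
For large $M_0$ we have $\ell\ll L\ll1$. We may therefore regard functions supported in $B_{3L}$ as functions on $\T^3$.

\begin{lemma}[Building blocks]\label{block}
There is a divergence-free and mean-free pair $\W$ on $[0,\tau]\times\T^3$, supported in $B_{3L}$, with the following properties. It is continuous in $H^1_x$, Lipschitz in $L^1_x$, and zero at $t=0$ and $t=\tau$.
\begin{enumerate}
\item[(i)] $\partial_t\W+Q(\W,\W)=\PP G$, where $\|G(t)\|_1\lesssim\beta L^{-1}\log S$.
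\item[(ii)] $\|\W(t)\|_2^2\lesssim\beta\lesssim\|\W(\tau/2)\|_2^2$. The mean stress $T=\tau^{-1}\int_0^\tau\W\odot\W\,dt$ satisfies
\[
\Big|\int T\,dx-\beta\e\Big|\lesssim\beta\ell/L
\]
for a fixed $\e\in\mathbb M\setminus\{0\}$. In case (M) both components of $\e$ are nonzero.
\item[(iii)] There is a \emph{core}, which is a point in case (H) and a line in case (M), that moves with constant velocity. If $\rho$ is the distance to the core, then for $k=0,1$
\[
|\nabla^k\W|\lesssim\frac{c\,r^3}{(r+\rho)^{3+k}}\ \text{ with }r=r(t)\le\ell\quad\text{in case (H)},\qquad
|\nabla^k\W|\lesssim\frac{c\,\ell^2}{(\ell+\rho)^{2+k}}\quad\text{in case (M)}.
\]
\item[(iv)] $|\W|_{0,\infty}\lap S^b$, $|\W|_{1,2}\lap S^{\frac12+\kappa}$, and $|\W|_{k,1}\lap S^{1-b+k\kappa}$ for $k=0,1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X(t)=c(t-\tau/2)$, so that $|X|\le L/2$. Let $\mathbf e_1$ be the first coordinate vector.

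\emph{Case (H).} Let $\Psi(x)=\frac12\psi(|x|)\,\mathbf e_1\times x$, where $\psi(r)=\frac52-\frac32r^2$ for $r\le1$ and $\psi(r)=r^{-3}$ for $r\ge1$. The field $H=\curl\Psi$ is Hill's vortex \cite{Hill,Lamb}. It is Lipschitz, it is smooth up to the unit sphere from each side, and it solves
\[
-\partial_1H+H\cdot\nabla H+\nabla\pi=0,\qquad\text{with }\pi=H_1-\tfrac12|H|^2\text{ for }|x|\ge1 .
\]
Inside the unit ball, $H_1=\frac52-\frac32x_1^2-3(x_2^2+x_3^2)$ and $H_2=\frac32x_1x_2$. Outside, $H=-\frac12\nabla(x_1|x|^{-3})$. The integral of $H_1^2-H_2^2$ is $\frac{29}{20}|B_1|$ over the ball and $\frac1{20}|B_1|$ over its complement. By axisymmetry, $\int H\mathring\otimes H$ is therefore a positive multiple of $\mathbf e_1\mathring\otimes\mathbf e_1$.

With $z=x-X(t)\mathbf e_1$ and $r(t)=\ell\sin(\pi t/\tau)$, define the first component of $\W$ as
\[
\curl\big(\chi_0(z/L)\,c\,r\,\Psi(z/r)\big).
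\]
Since $\Psi$ is homogeneous of degree $-2$ outside the unit ball, (iii) holds, and $\nabla^2\W$ is a measure of mass $\lesssim c\ell$. These bounds give (iv). Scaling gives (ii), because the cut-off changes $\int\W\odot\W\,dx$ by $O(c^2\ell^6L^{-3})$.

Let $G=\partial_t\W+\W\cdot\nabla\W+\nabla\big(\chi_0(z/L)c^2\pi(z/r)\big)$. The variation of $r$ contributes at most $C|\dot r|\,cr^2(r+|z|)^{-3}$ on $\{|z|\le2L\}$. The integral of this is $\lesssim c\ell^3\tau^{-1}\log(L/\ell)\lesssim\beta L^{-1}\log S$. The other terms cancel for $|z|<L$. They are $O(c^2\ell^3L^{-4})$ for $L\le|z|\le2L$. This proves (i).

\emph{Case (M).} Let $k_1$ be the first positive zero of the Bessel function $J_1$. For $z\in\R^2$ put
\[
\phi(z)=-\frac{2J_1(k_1|z|)}{k_1J_1'(k_1)}\,\frac{z_2}{|z|}\quad(|z|\le1),\qquad
\phi(z)=(|z|^{-2}-1)z_2\quad(|z|\ge1).
\]
Then $\phi$ is $C^1$, it vanishes on the unit circle, and $-\Delta\phi=k_1^2\phi\,1_{|z|<1}$. Hence $\phi$ is $C^2$ with bounded third derivatives. The Lamb--Chaplygin dipole $H=(1+\partial_2\phi,-\partial_1\phi)$ solves
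\[
-\partial_1H+H\cdot\nabla H+\nabla\pi=0,\qquad \pi=\tfrac12\big(1-|\nabla\phi|^2-k_1^2\phi^21_{|z|<1}\big).
\]
Here $|\nabla^k\pi|\lesssim(1+|z|)^{-2-k}$ for $k=0,1$.

Let $\theta=\Theta(\phi)1_{|z|<1}\not\equiv0$, where $\Theta\ge0$ is smooth and vanishes near $0$. Then $\theta\in C_c^\infty$ and $-\partial_1\theta+H\cdot\nabla\theta=0$. So the $x_3$-independent pair
\[
\W^0=\big((H_1,H_2,\theta),\ (0,0,\theta)\big)
\]
is a travelling wave of ideal MHD with velocity $\mathbf e_1$ and pressure $\pi$. Put $\e=\frac12\int_{\R^2}\W^0\odot\W^0dz$. The $(3,1)$ entry of each component of $2\e$ is $\int\theta H_1$. This equals $\int\theta>0$, because $\theta\,\partial_2\phi$ is the derivative of a compactly supported function.

We have $\W^0=\curl\Psi$ with
\[
\Psi=\big((\nabla^\perp\Delta^{-1}\theta,\ \phi+z_2),\ (\nabla^\perp\Delta^{-1}\theta,\ 0)\big),\qquad
|\nabla^k\Psi|\lesssim(1+|z|)^{-1-k}\quad(k\le3).
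\]
Now let $z=(x_1-X(t),x_2)$ and $\varpi=(\ell^2+|z|^2)^{1/2}$. Let $\chi_1$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Taking the product over the four choices of signs, define
\[
\chi=\prod_{\pm,\pm}\chi_1\Big(\frac{L/2\pm X(t)\pm x_3}{\varpi}\Big),\qquad
\W=\curl\big(\chi\,c\,\ell\,\Psi(z/\ell)\big).
\]
This is a tube supported in $\{\varpi+|X|+|x_3|\le L/2\}$. It first lengthens and then shortens while it moves sideways. Each space derivative of $\chi$ costs a factor $\varpi^{-1}$, and a time derivative costs $c\varpi^{-1}$. This gives (iii), also for $k=2$. From it follow (iv) and the $L^2$ bounds in (ii).

Define $G$ as the left side of the ideal MHD equations for $\W$, with the pressure $\chi c^2\pi(z/\ell)$. It vanishes wherever $\chi$ is locally $0$ or $1$. For fixed $t$ and $z$, the remaining values of $x_3$ form a set of measure at most $4\varpi$, on which $|G|\lesssim c^2\ell^2\varpi^{-3}$. Hence $\|G\|_1\lesssim c^2\ell^2\int_{\varpi\le L}\varpi^{-2}dz$, which proves (i).

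Finally, the set $\{(t,x_3):|X|+|x_3|\le L/2\}$ has area $\tau L/2$. For fixed $z$, we have $\W=c\W^0(z/\ell)$ on all of it except a part of area $O(\tau\varpi)$. So $|\int T-\beta\e|\lesssim\int c^2\ell^4\varpi^{-3}dz\lesssim c^2\ell^3=\beta\ell/L$.
\end{proof}

Let $\mathcal O$ be the finite set of rotations that Lemma \ref{geom} associates with $\e$. For $O\in\mathcal O$ and $y\in\T^3$, let $\W_{O,y}$ be $\W$ rotated by $O$, translated by $y$, and shifted in time to the present slot. Let $T_O$ be the mean stress of $\W_{O,0}$, and set
\[
F_{O,y}=\partial_t\W_{O,y}+Q(\W_{O,y},\W_{O,y}).
\]
By Lemma \ref{block} and \eqref{skew},
\begin{equation}\label{F}
\|\Delta_jF_{O,y}(t)\|_1\lesssim\la^{4\alpha-4}S^{1+\ve^2}\log S,\qquad
\overline F_{O,y}=\PP\dv T_O(\cdot-y),\qquad \|T_O\|_1\lesssim\beta .
\end{equation}

\subsection{Sampling densities}
All blocks have the same amplitude. The old stress determines how often each position and orientation should be used.

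Write $\overline g_n=\dv R$, where the two components of $R$ are
\[
R_{ij}=\partial_j\Delta^{-1}(\overline g_n)_i\pm\partial_i\Delta^{-1}(\overline g_n)_j ,
\]
with $+$ for the velocity and $-$ for the magnetic field. Since $\overline g_n$ is divergence-free, $R$ takes values in $\mathbb M$. By Lemma \ref{supply},
\[
\|R\|_1+\la^{-1}\|\nabla R\|_1\lesssim\la^{-\sigma}[\overline g_n]_n\lesssim M_0^{-\delta}\beta .
\]
With the functions $\phi_O$ of Lemma \ref{geom}, let $\varrho_O=\phi_O(-R/\beta)+\varrho_*$. For large $M_0$ there is a constant $\varrho_*\ge0$ for which $\sum_O\int\varrho_O\,dy=1$. Then
\begin{equation}\label{dens}
\beta\sum_O\varrho_O\,\e_O=-R,\qquad \|\nabla\varrho_O\|_1\lesssim\la .
\end{equation}
We write $\E$ for the average over $(O,y)$ with respect to the probability measure $\varrho_O(y)dy$. This is an auxiliary measure, unrelated to $\mathbf P$.

\subsection{Velocity and magnetic perturbations}
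Call an old vortex $w_i$, $m\le i<n$, \emph{thick} if $2^{n-i}\ge S_i^\kappa$, and \emph{thin} otherwise. Define the drift
\[
D=Z_n+\sum_{i<n}v_i+\sum_{w_i\ {\rm thick}}w_i .
\]
On each slot a pair $(O,y)$ will be selected in Lemma \ref{balance}. We write $F=F_{O,y}$ for the selected pair.

\medskip
\paragraph{\bf $\bullet$ Principal part.}
Set $w_n=\W_{O,y'}$, where $|y'-y|<2^{-J}$. The point $y'$ is chosen so that, during the whole closed slot, the core of $w_n$ stays at distance greater than
\[
d:=\frac{2^{-J}}{C_0(n+1)}\approx\la^{-1}
\]
from the core of each old vortex that can meet it. In case (M) this is required only for parallel cores. Distances are measured in a Euclidean chart that contains both supports.

Such a point exists. Both cores move with constant velocity, so each old vortex excludes a closed set of points $y'$ that lies within distance $d$ of a plane. These sets cover a volume $\lesssim nd\,4^{-J}$ of the ball of radius $2^{-J}$. For a large absolute constant $C_0$, a nonempty open set remains. We take its first point in a fixed dense sequence.

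\medskip
\paragraph{\bf $\bullet$ Temporal corrector.}
On the slot let
\[
v^{(o)}(t)=-\int_{t_0}^t\big(P_J(F-\overline F)+g_n-\overline g_n\big)\,dt'.
\]
It vanishes at both ends of the slot, and its frequencies are at most $2^{J+1}\approx\la$. Lemma \ref{supply} gives $\|\Delta_jg_n\|_1\lesssim\la^{4\alpha-4}S$. With \eqref{F} we get $\|v^{(o)}\|_1\lap\tau\la^{4\alpha-4}S$, and hence
\begin{equation}\label{vo}
|v^{(o)}|_{k,q}\lap S^{1-b}\qquad(0\le k\le3,\ 1\le q\le\infty).
\end{equation}

\medskip
\paragraph{\bf $\bullet$ Dissipative corrector.}
Let $\Pi_j$ be the $L^2$-orthogonal projection onto the divergence-free pairs with frequencies $2^{j-2}\le|\xi|\le2^{j+2}$. For $j\ge0$, let $V_j$ take values in the range of $\Pi_j$ and solve the linear ordinary differential equation
\begin{equation}\label{V}
\partial_tV_j+\A V_j+\Pi_jQ(D,V_j)=-1_{j\le J}\,\Delta_j\big(\overline F-\E\overline F_{O,y}\big).
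\end{equation}
It starts from zero when level $n$ becomes active, and it is continued from each slot to the next. On a bounded time interval only finitely many $V_j$ are nonzero. We define
\[
v^{(d)}=\sum_{j\ge0}\wD_jV_j,\qquad v_n=v^{(o)}+v^{(d)} .
\]

\begin{lemma}[Balancing]\label{balance}
The pairs $(O,y)$ can be selected, measurably with respect to $\mathcal F_{t_0}$ on each slot, so that for all $t$ and $j$
\begin{equation}\label{Vb}
\|V_j(t)\|_2\lap S^a\la^{2\alpha-\frac52}\min\big\{2^{\frac54(j-n)},\,2^{-4(j-n)}\big\}.
\end{equation}
\end{lemma}

\begin{proof}
Split $V_j=\sum_{m\le n}V_j^m$, where $V_j^m$ solves \eqref{V} with the right side multiplied by $1_{I_m}$. By \eqref{skew}, solutions of the homogeneous equation decay in $L^2$ at least at the rate $\nu2^{2\alpha(j-2)}$, where $\nu=\min\{\nu_1,\nu_2\}$. This holds however large the drift is.

\emph{Step 1: selection on $I_m$.} For $m\ge1$ and $t\in I_m$ put
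\[
X_j(t)=e^{-2^m(t-2^{-m})}V_j^m(t),\qquad \mu_j=\nu2^{2\alpha(j-2)}+2^m .
\]
For $m=0$ omit the exponential and the term $2^m$. In both cases $\|V_j^m\|_2\lesssim\|X_j\|_2$ on $I_m$. On each slot define
\[
\omega_j^2=S^{2a+13\ve}\,\la^{6\alpha-5}\,\mu_j^{-1}\,2^{5(j-n)-12(j-n)_+},\qquad
\Phi=\sum_{j\le J}\Big(\frac{\|X_j\|_2}{\omega_j}\Big)^{2N},
\]
where the integer $N$ is fixed below. Within $I_m$, neither $\omega_j$ nor $J$ decreases from one slot to the next. In particular $X_j=0$ for $j>J$, and updating the parameters does not increase $\Phi$. Initially $\Phi=0$. We show that if $\Phi(t_0)\le1$, then some choice of $(O,y)$ gives $\Phi(t_0+\tau)<1$.

The drift on the slot does not depend on $(O,y)$. Duhamel's formula therefore gives
\[
X_j(t_0+\tau)=A_j+\Xi_j(O,y),\qquad \|A_j\|_2\le e^{-\mu_j\tau}\|X_j(t_0)\|_2,\qquad \E\,\Xi_j=0,
\]
where $A_j$ is independent of $(O,y)$. By \eqref{F} we have $\|\Xi_j\|_2\lesssim\tau\beta2^{5j/2}$. Since $\tau\beta^2\le S^{2a}\la^{6\alpha-10}$ and $2^{J-n}\le2S^\ve$, it follows that
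\begin{equation}\label{incr}
\|\Xi_j\|_2^2\lesssim\tau^2\beta^22^{5j}\lesssim\mu_j\tau\,S^{-\ve}\omega_j^2\qquad(j\le J).
\end{equation}
Moreover $\mu_j\tau\le1$ for $j\le J$, if $M_0$ is large.

In a Hilbert space, Taylor's formula and $\E\,\Xi=0$ imply
\[
\E\|A+\Xi\|^{2N}\le\|A\|^{2N}+C_N\,\E\big(\|A\|^{2N-2}\|\Xi\|^2+\|\Xi\|^{2N}\big).
\]
Let $x_j=\|X_j\|_2^2/\omega_j^2$. By \eqref{incr} and Young's inequality,
\begin{align*}
\E\,x_j(t_0+\tau)^N&\le\big(1-\tfrac12\mu_j\tau\big)x_j(t_0)^N+C\mu_j\tau\big(S^{-\ve}x_j(t_0)^{N-1}+S^{-\ve N}\big)\\
&\le\big(1-\tfrac14\mu_j\tau\big)x_j(t_0)^N+C'\mu_j\tau S^{-\ve N}.
\end{align*}
We have $\sum_{j\le J}\mu_j\lesssim2^{3J}\lesssim S^{3/\eta+3}$. Fix $N$ with $\ve N\ge3/\eta+4$. Since $\mu_j\ge\nu/32$, we obtain for large $M_0$
\[
\E\,\Phi(t_0+\tau)\le1-\tfrac{\nu}{128}\tau+C''\tau S^{-1}<1 .
\]
The value $\Phi(t_0+\tau)$ is continuous in $y$, so it is less than $1$ on a nonempty open set of pairs $(O,y)$. We select the first such pair in a fixed dense sequence. This choice is $\mathcal F_{t_0}$-measurable. The bound \eqref{incr} also controls the increment over any part of the slot. Hence $\|V^m_j\|_2\lesssim\omega_j$ throughout $I_m$.

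\emph{Step 2: earlier intervals.} Let $t\in I_m$. Since $\mu_j\gtrsim2^{2\alpha j}$ and $\frac54<\frac52-\alpha\le\frac32$, the weight $\omega_j$ is bounded by the right side of \eqref{Vb}. This settles $V_j^m$.

Now let $m<m'\le n$. The values of $S$ on $I_{m'}$ are $\lesssim2^{m'-m}S$, so the term $m'=m+1$ obeys the same bound. If $m'\ge m+2$, then $V_j^{m'}$ has been unforced for a time at least $2^{-m-1}$. The term $2^{m'}$ in $\mu_j$ and the decay together give the extra factor
\[
\big(2^{2\alpha j-m'}\big)^{1/2}\exp\big(-\nu2^{2\alpha(j-2)-m-1}\big)\lesssim2^{-(m'-m)/2}.
\]
The larger values of $S$ cost at most a factor $C2^{(a+7\ve)(m'-m)}$. Since $a+7\ve<1/2$, the sum over $m'$ converges.
\end{proof}

\subsection{Verification of inductive estimates}
Lemma \ref{block} gives \eqref{iw}, because $1-b+\kappa\le\frac12$. It also gives the last sentence of Proposition \ref{main}. Estimate \eqref{iv} follows from \eqref{vo} and \eqref{Vb}. The constants in these bounds do not involve the constants of earlier levels. Estimate \eqref{iww} is part of the next lemma.

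\begin{lemma}\label{ww}
For $i<n$ we have $\|w_i\otimes w_n\|_1\lap\la^{4\alpha-5}S^{1-\kappa}$ and $\|\nabla(w_i\otimes w_n)\|_1\lap\la^{4\alpha-4}S$.
\end{lemma}

\begin{proof}
Let $\rho$ and $\rho_i$ be the distances to the two cores. All integrals are taken over the ball of radius $3L$ that contains the support of $w_n$. By \eqref{mono} and \eqref{sizes}, both $c\ell$ and $c_i\ell_i$ are $\lap\la^{2\alpha-2}S^{b-\kappa}$. Below, $k\in\{0,1\}$.

In case (H), Lemma \ref{block}(iii) gives $|\nabla^kw_i|\lap\la^{2\alpha-2}S\rho_i^{-1-k}$. Where $\rho\le d/2$ we have $\rho_i\ge d/2$, and so $|\nabla^kw_i|\lap S\la^{2\alpha-1+k}$. There we use $|w_n|_{k,1}\lap S^{k-1}$. Where $\rho>d/2$ we have $|\nabla^kw_n|\lap S^{-1}\la^{2\alpha-1+k}$, and we use $\int|\nabla^kw_i|\lap S\la^{2\alpha-4+k}$. Both regions give the stated bounds.

In case (M), put $\varpi=\ell+\rho$ and $\varpi_i=\ell_i+\rho_i$. Lemma \ref{block}(iii) gives
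\[
\ell^{-1}|w_i\otimes w_n|+|\nabla(w_i\otimes w_n)|\lap\la^{4\alpha-4}S\,\big(\varpi^{-2}\varpi_i^{-1}+\varpi^{-1}\varpi_i^{-2}\big).
\]
It suffices to show that the last bracket has integral $\lap1$.

If the cores are not parallel, their angle is bounded below, since $\mathcal O$ is finite. Then $\varpi_i^{-1}$ has integral $\lesssim\log S$ along each segment parallel to the new core, and $\varpi^{-2}$ has integral $\lesssim\log S$ over the cross-section. The second term is treated symmetrically.

If the cores are parallel, then $\max\{\varpi,\varpi_i\}\ge d/2$. The bracket is then $\lesssim d^{-1}(\varpi^{-2}+\varpi_i^{-2})$, and its integral is $\lesssim Ld^{-1}\log S\lap1$.
\end{proof}

\section{Reynolds and magnetic stresses}\label{sec5}

It remains to prove \eqref{ie}. The velocity and magnetic errors are estimated together.

\subsection{Decomposition of the new error}
Write $\{f,g\}=Q(f,g)+Q(g,f)$ and $F'=F_{O,y'}$. Apply $\wD_j$ to \eqref{V}, use $\wD_j\Pi_jQ=\wD_jQ$, and sum over $j$. This gives
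\[
(\partial_t+\A)v^{(d)}+\sum_j\wD_jQ(D,V_j)=-P_J\big(\overline F-\E\overline F_{O,y}\big).
\]
We also have $Z_n+Y_{n-1}=D+\sum_{\rm thin}w_i$ and $P_J\overline g_n=\overline g_n$. With the definition of $v^{(o)}$, the error $e_n=f_n-f_n'+g_n$ becomes
\[
e_n=e_{osc.1}+e_{osc.2}+e_{lin}+e_{com}+e_{corr}+e_{int},
\]
where
\begin{align*}
e_{osc.1}&=F'-P_JF,\qquad e_{osc.2}=P_J\big(\overline g_n+\E\overline F_{O,y}\big),\qquad e_{lin}=\A w_n,\\
e_{com}&=\sum_j\big(Q(D,\wD_jV_j)-\wD_jQ(D,V_j)\big)+Q(v^{(d)},D),\\
e_{corr}&=\A v^{(o)}+\{D,v^{(o)}\}+Q(v_n,v_n)+\sum_{w_i\ \rm thin}\{w_i,v_n\},\\
e_{int}&=\Big\{Z_n+\sum_{i\le n}v_i,\ w_n\Big\}+\sum_{i<n}\{w_i,w_n\}.
\end{align*}

\subsection{Verification of the decay estimate}
For $0<h\le1$, we say that $f$ is \emph{of type $(A,h)$} if
\[
\|\Delta_jf\|_1\lesssim\la^{4\alpha-4}A\min\{1,2^{j-n}h\}\qquad\text{for all }j\ge0 .
\]
By Lemma \ref{type}, this implies
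\begin{equation}\label{gain}
[f]_n\lesssim(n+1)\,M\,S^{-1}Ah^\eta .
\end{equation}
The same lemma shows that $\PP\dv R$ is of type $(A,h)$ if $\|\dv R\|_1\lesssim\la^{4\alpha-4}A$ and $\|R\|_1\lesssim\la^{4\alpha-5}Ah$. For products we use H\"older's inequality in the form
\[
\|\nabla^kf\otimes g\|_1\le\la^{4\alpha-5+k}\,|f|_{k,q}\,|g|_{0,q'} .
\]

\medskip
\paragraph{\bf $\bullet$ Oscillation errors.}
The force $F'$ is a translate of $F$ by less than $2^{-J}$. By \eqref{F}, both $F'-F$ and $(1-P_J)F$ are of type $(S^{1+\ve^2}\log S,\,S^{-\ve})$.

By \eqref{F} and \eqref{dens},
\[
e_{osc.2}=P_J\PP\dv R',\qquad R'=\sum_O\big(\varrho_O*T_O-\beta\varrho_O\,\e_O\big).
\]
We have $\|\nabla R'\|_1\lesssim\beta\la$. Since $T_O$ is supported in $B_{3L}$, Lemma \ref{block}(ii) gives $\|R'\|_1\lesssim\beta(\la L+\ell/L)\lesssim\beta S^{-\ve^2}$. So $e_{osc.2}$ is of type $(S,S^{-\ve^2})$. For $\ve\le\eta/2$, \eqref{gain} yields
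\begin{equation}\label{osc}
[e_{osc.1}]_n+[e_{osc.2}]_n\lesssim MS^{-\eta\ve^2}\log^2S .
\end{equation}

Each remaining term gains a power of $S$ that is independent of $\ve$. From now on, types are therefore stated up to a factor $S^{C\ve}$.

\medskip
\paragraph{\bf $\bullet$ Linear error.}
By Lemma \ref{block}(iv),
\begin{align*}
\|\Delta_j\A w_n\|_1&\lesssim2^{(2\alpha-2)j}\min\big\{\|\nabla^2w_n\|_1,\,2^j\|\nabla w_n\|_1\big\}\\
&\lap\la^{4\alpha-4}S^{1-b+2\kappa}\,2^{(2\alpha-2)(j-n)}\min\{1,2^{j-n}S^{-\kappa}\}.
\end{align*}
We sum as in the proof of Lemma \ref{type}, with $1-\sigma$ replaced by $1-\sigma-(2\alpha-2)=2\alpha-2+\eta\in(0,1)$. The result is
\begin{equation}\label{lin}
[e_{lin}]_n\lap MS^{\,2\kappa-b-\kappa(2\alpha-2+\eta)} .
\end{equation}

\medskip
\paragraph{\bf $\bullet$ Commutator errors.}
We first claim that
\begin{equation}\label{D}
|D|_{0,6}\lesssim|D|_{1,2}\lap S^\vartheta .
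\end{equation}
The first inequality is Sobolev's. By \eqref{Z1} and \eqref{iv}, the fields $Z_n$ and $v_i$ contribute $\lap S^{1/2}$ to $|D|_{1,2}$. Let $w_i$ be thick, so that $\Lambda:=2^{n-i}\ge S_i^\kappa$. By \eqref{iw} and \eqref{mono},
\[
|w_i|_{1,2}\lap\Lambda^{\frac32-2\alpha}S_i^{\frac12+\kappa}\le S_i^{\frac12(1+(5-4\alpha)\kappa)}=S_i^{\vartheta(1+\eta\kappa)}\le(S_i\Lambda^\eta)^\vartheta\le S^\vartheta .
\]
There are at most $2n+1\lap1$ terms in $D$, so \eqref{D} follows.

By Lemma \ref{comm}(i) and (ii), $e_{com}=\PP\dv R''$ with
\[
\|\dv R''\|_1\lesssim\|\nabla D\|_2\sum_j\|V_j\|_2,\qquad
\|R''\|_1\lesssim\|\nabla D\|_2\sum_j2^{-j}\|V_j\|_2 .
\]
By \eqref{Vb} and \eqref{D}, $e_{com}$ is of type $(S^{a+\vartheta},1)$. Only the gradient of $D$ enters here, because transport by $D$ is part of \eqref{V}.

\medskip
\paragraph{\bf $\bullet$ Corrector errors.}
By \eqref{vo}, $\A v^{(o)}$ is of type $(S^{1-b},1)$. By \eqref{vo} and \eqref{D}, $\{D,v^{(o)}\}$ is of type $(S^{1-b+\vartheta},1)$. By \eqref{iv}, $Q(v_n,v_n)$ is of type $(S^{2a},1)$. All three exponents are at most $a+\vartheta$.

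Now let $w_i$ be thin, so that $1\le\Lambda=2^{n-i}\le S_i^\kappa$ and $\ell_i\lap\la^{-1}$. We claim that $\{w_i,v_n\}$ is of type
\begin{equation}\label{thin}
\big(S^a(S_i\Lambda^{5-4\alpha})^{1/2},\ 1\big).
\end{equation}
In case (H), Lemma \ref{block}(iv) gives
\[
|w_i|_{0,1}+|w_i|_{1,1}\lap\Lambda^{3-2\alpha}\le(S_i\Lambda^{5-4\alpha})^{1/2},
\]
and we use $|v_n|_{0,\infty}+|v_n|_{1,\infty}\lap S^a$.

In case (M) we integrate first along the segments parallel to the core of $w_i$ that lie in its supporting ball. Their length is at most $6L_i\le\min\{1,6\Lambda\la^{-1}\}$. By the Cauchy--Schwarz inequality, Lemma \ref{comm}(iii) and \eqref{iv}, the integral of $|\nabla^kv_n|$ over such a segment is $\lap\Lambda^{1/2}\la^{2\alpha-2+k}S^a$ for $k=0,1$. The bound of Lemma \ref{block}(iii) for $|\nabla^kw_i|$ has integral
\[
\lap c_i\ell_i^{2-k}\lap S_i^{1/2}\Lambda^{2-2\alpha}\la^{2\alpha-3+k}
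\]
over the cross-section. Multiplying these bounds gives \eqref{thin}.

Finally,
\[
S_i\Lambda^{5-4\alpha}\le(S_i\Lambda^\eta)^{2\vartheta}\le S^{2\vartheta}.
\]
Indeed, the first inequality holds at $\Lambda=1$ and is an equality at $\Lambda=S_i^\kappa$, and the logarithms of both sides are affine in $\log\Lambda$. So $e_{corr}$ is also of type $(S^{a+\vartheta},1)$, and
\begin{equation}\label{corr}
[e_{com}]_n+[e_{corr}]_n\lap MS^{a+\vartheta-1}.
\end{equation}

\medskip
\paragraph{\bf $\bullet$ Interaction errors.}
The field $f=Z_n+\sum_{i\le n}v_i$ satisfies $|f|_{0,\infty}+|f|_{1,\infty}\lap S^{1/2}$, by \eqref{Z1} and \eqref{iv}. Lemma \ref{block}(iv) gives $|w_n|_{0,1}\lap S^{1/2-\kappa}$ and $|w_n|_{1,1}\lap S^{1/2}$. So $\{f,w_n\}$ is of type $(S,S^{-\kappa})$. By Lemma \ref{ww}, each $\{w_i,w_n\}$ is of the same type. Hence
\begin{equation}\label{int}
[e_{int}]_n\lap MS^{-\eta\kappa}.
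\end{equation}

By \eqref{cond}, the exponents in \eqref{lin}, \eqref{corr} and \eqref{int} are negative, and they do not depend on $\ve$. For small $\ve$, these three bounds and \eqref{osc} give $[e_n]_n\lesssim MS^{-2\delta}\log^2S$. Since $S\ge M_0$ is large, \eqref{ie} follows. This completes the proof of Proposition \ref{main}.\hfill$\square$

\section{Proof of main results}\label{sec6}

\paragraph{\bf Proof of Theorem \ref{thm2}}
\emph{Convergence.} By \eqref{iw}, \eqref{iv} and interpolation,
\[
\|w_n+v_n\|_{H^s}\lap\beta^{1/2}(\la S^\kappa)^s,\qquad
\|w_n+v_n\|_p^p\lap\beta\,(\la^{2\alpha-1}S^b)^{p-2}.
\]
By \eqref{sp} and \eqref{par}, for small $\ve$ both quantities are $\lesssim M^*(t)^C2^{-\delta'n}$ with some $\delta'>0$. On $[T_1,T_2]$ we have $M^*\le C(T_1)M_0K(T_2)^4$. For $H^3$ data this also holds with $T_1=0$. So $Y_n$ converges in $C([T_1,T_2];H^s_x\cap L^p_x)$ to an adapted process $Y$. Its norm there is bounded by a polynomial in $K(T_2)$. We set $Y(0)=0$.

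By \eqref{L2}, for $t\in I_m$,
\begin{equation}\label{nearzero}
\|Y(t)\|_2\lesssim\sum_{n\ge m}\beta_n^{1/2}\lesssim M_0^{1/2}K(t)^2(m+1)^{1/2}.
\end{equation}
This bound grows only logarithmically as $t\to0$. With Lemma \ref{noise}, it follows that $U=Z+Y$ satisfies \eqref{class}.

\emph{The equation.} By \eqref{tele}, $f_n=e_n+(1-P_n)\sum_{i=m}^nE_i$ on $I_m$. Then \eqref{ie} and \eqref{sumE} give
\[
\sum_j2^{-j}\|\Delta_jf_n\|_1\lesssim2^{-\sigma n}M^*(t).
\]
Also $Z_n\to Z$ and $Y_n\to Y$ in $L^2_x$, locally uniformly on $(0,\infty)$. Hence $Y$ satisfies the equation in \eqref{Yeq} in the weak sense, integrated over any interval $[t',t]$ with $t'>0$.

For $H^3$ data, $Y$ is continuous at $0$ and $Y(0)=0$, so we may let $t'\to0$. For $L^2$ data we take $t'=2^{-m}$. All the $w_n$ vanish at this time, and $S_n\ge2^{\sigma m}$ for $n\ge m$. By \eqref{L2},
\[
\|Y(2^{-m})\|_2\lesssim M_0^{1/2}K(1)^2(m+1)^{1/2}2^{-\sigma m/10}\longrightarrow0 .
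\]
By \eqref{nearzero}, we can pass to the limit in the time integrals. Thus $U$ is a solution in the sense of Definition \ref{def}.

\emph{Non-uniqueness.} Fix $0<T_1<T_2$ and $K_*\ge1$, and work on the event $\{K(T_2)\le K_*\}$. Constants may now depend on $T_1$ and $K_*$. Fix $m$ such that $I_m\cap[T_1,T_2]$ has nonempty interior. For large $M_0$ this set contains a slot of level $m$. At the midpoint of that slot, $\|w_m\|_2^2\gtrsim\beta_m\ge M_0$. At the same time, by \eqref{iww}, \eqref{L2} and $\kappa\ge3/4$,
\[
\sum_{n>m}|\langle w_m,w_n\rangle|\lesssim\sum_{n>m}\beta_nS_n^{-1/2}\lesssim M_0^{1/2},\qquad
\|Z\|_2+\sum_{n\ge m}\|v_n\|_2\lesssim M_0^{2/5}.
\]
Testing $U$ against $w_m/\|w_m\|_2$, we obtain
\[
\sup_{[T_1,T_2]}\|U\|_2\ge C^{-1}M_0^{1/2}-CM_0^{2/5}.
\]
Since $K_*$ is arbitrary, this supremum tends to infinity in probability as $M_0\to\infty$. For each fixed $M_0$ it is almost surely finite. Therefore the solutions, indexed by $M_0$, have infinitely many different laws on $[T_1,T_2]$.\hfill$\square$

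\medskip
\paragraph{\bf Proof of Theorem \ref{thm1}}
For $\alpha=1$, \eqref{kappa} gives $\kappa_1=\sqrt3/2$ and $\eta_1=1-1/\sqrt3$. Hence $s_1=(3-\sqrt3)/6$ and $p_1=(3+\sqrt3)/2$. Cases (i) and (ii) are cases (M) and (H) of Theorem \ref{thm2}.\hfill$\square$

\section{Appendix: Standard tools}

\begin{lemma}[Geometric lemma]\label{geom}
Let $\e$ be as in Lemma \ref{block}, and let $\e_O=O\e O^\top$, taken componentwise. There are a finite set $\mathcal O\subset SO(3)$ and Lipschitz functions $\phi_O:\mathbb M\to[0,\infty)$ with $\phi_O(0)=0$, such that
\[
\sum_{O\in\mathcal O}\e_O=0,\qquad R=\sum_{O\in\mathcal O}\phi_O(R)\,\e_O\quad\text{for all }R\in\mathbb M .
\]
\end{lemma}

\begin{proof}
The trace-free symmetric matrices and the skew-symmetric matrices are inequivalent irreducible representations of $SO(3)$. Hence the orbit of $\e$ spans $\mathbb M$. Choose finitely many rotations whose images of $\e$ span $\mathbb M$. Let $\mathcal O$ consist of all their left multiples by the rotations of the cube.

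No nonzero element of $\mathbb M$ is invariant under the rotations of the cube, so $\sum_O\e_O=0$. Write $R=\sum_Ol_O(R)\e_O$ with linear forms $l_O$, and put $\phi_O(R)=l_O(R)+C|R|$ with $C$ large.
\end{proof}

\begin{lemma}\label{type}
If $f$ is of type $(A,h)$, then $[f]_n\lesssim(n+1)\la^{-\eta}Ah^\eta$. If $\|\dv R\|_1\lesssim\la^{4\alpha-4}A$ and $\|R\|_1\lesssim\la^{4\alpha-5}Ah$, then $\PP\dv R$ is of type $(A,h)$.
\end{lemma}

\begin{proof}
Since $4\alpha-5+\sigma=-\eta$,
\[
[f]_n\lesssim\la^{-\eta}A\Big((n+1)h+\sum_{l\ge1}2^{-(1-\sigma)l}\min\{1,2^lh\}\Big)\lesssim(n+1)\la^{-\eta}Ah^{1-\sigma},
\]
and $1-\sigma\ge\eta$. The second claim follows from $\|\Delta_j\PP\dv R\|_1\lesssim\min\{\|\dv R\|_1,\,2^j\|R\|_1\}$.
\end{proof}

\begin{lemma}\label{comm}
Let $z$ be a divergence-free vector field and let $f$ be a function.
\begin{enumerate}
\item[(i)] If $z\in H^1$ and the frequencies of $f$ are at most $2^{j+2}$, then $z\cdot\nabla\wD_jf-\wD_j(z\cdot\nabla f)=\dv R$, where $\|\dv R\|_1+2^j\|R\|_1\lesssim\|\nabla z\|_2\|f\|_2$.
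\item[(ii)] If $f\in H^1$ and the frequencies of $z$ lie in $[2^{j-2},2^{j+2}]$, then $z\cdot\nabla f=\dv R$, where $\|\dv R\|_1+2^j\|R\|_1\lesssim\|z\|_2\|\nabla f\|_2$.
\item[(iii)] If $\Gamma$ is a segment of length at most $1$ and $\la\ge1$, then $\|f\|_{L^2(\Gamma)}\lesssim\la\|f\|_2+\la^{-1}\|\nabla^2f\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $\wD_j$ as a convolution and use $\|z-z(\cdot-y)\|_2\le|y|\,\|\nabla z\|_2$. This gives
\[
\|z\,\wD_jf-\wD_j(zf)\|_1\lesssim2^{-j}\|\nabla z\|_2\|f\|_2 .
\]
Take $R=z\,\wD_jf-\wD_j(zf)$. The same bound applied to the derivatives of $f$ controls $\dv R$.

(ii) Write $z=\curl\psi$ with $\|\psi\|_2\lesssim2^{-j}\|z\|_2$, and take $R=\psi\times\nabla f$.

(iii) Cover $\Gamma$ by balls $\mathcal B$ of radius $\la^{-1}$ with bounded overlap. On each of them, Sobolev's embedding gives
\[
\|f\|^2_{L^\infty(\mathcal B)}\lesssim\la^3\|f\|^2_{L^2(\mathcal B)}+\la^{-1}\|\nabla^2f\|^2_{L^2(\mathcal B)} .
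\]
Multiply by $\la^{-1}$ and sum over the balls.
\end{proof}

\end{document}
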